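\documentclass[a4paper,10pt]{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\B}{\mathbb B}
\newcommand{\one}{\mathbf 1}
\newcommand{\Pois}{\mathcal P}
\DeclareMathOperator{\Per}{Per}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\title{Every Analytic Hypersurface is Locally a Nonlocal Minimal Surface}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove a converse to Hilbert's 19th problem for the nonlocal minimal surface equation
$$
p.v.\int_{\R^{n+1}}\frac{\one_{E^c}(Y)-\one_E(Y)}{|X-Y|^{n+1+s}}\,dY=0,\qquad X\in\partial E .
$$
For all $n\ge1$ and $s\in(0,1)$, every real analytic hypersurface coincides near each of its points with the boundary of a minimizer of the $s$-perimeter. Moreover, every closed embedded analytic hypersurface solves the equation everywhere, once the set it bounds is suitably changed at a positive distance from it.
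\end{abstract}

\tableofcontents

\section{Introduction}

Nonlocal minimal surfaces describe interfaces between phases that interact over long distances. Let $n\geq1$, $s\in(0,1)$ and $\lambda=\frac{n+1+s}2$. Caffarelli, Roquejoffre and Savin \cite{CRS} introduced the $s$-perimeter of a set $E\subset\R^{n+1}$ in an open set $\Omega$,
$$
\Per_s(E,\Omega)=\frac12\iint_{(\R^{n+1})^2\setminus(\Omega^c)^2}\frac{|\one_E(X)-\one_E(Y)|}{|X-Y|^{2\lambda}}\,dX\,dY .
$$
We call $E$ a \emph{minimizer in $\Omega$} if it minimizes this quantity among all sets that agree with $E$ outside $\Omega$. At regular boundary points of a minimizer the nonlocal mean curvature
$$
H_E(X)=p.v.\int_{\R^{n+1}}\frac{\one_{E^c}(Y)-\one_E(Y)}{|X-Y|^{2\lambda}}\,dY
$$
vanishes. In this article we ask which hypersurfaces can arise in this way.

For a classical elliptic equation with analytic data, the solution of Hilbert's 19th problem (see e.g.\ \cite{Friedman,Morrey}) says that smooth solutions are analytic. The equation then singles out a very thin class of analytic functions. In the nonlocal setting, Barrios, Figalli and Valdinoci \cite{BFV} showed that $C^{1,\alpha}$ nonlocal minimal surfaces are smooth. Albanese, Fiscella and Valdinoci \cite{AFV} studied Gevrey regularity for linear integro-differential equations, and Blatt \cite{Blatt} proved local analyticity for a class of semilinear ones. These works look for properties that all local solutions share.

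Our main result is that for nonlocal minimal surfaces there is no such property beyond analyticity.

\begin{theorem}\label{thm:local}
There is a $\kappa=\kappa(n,s)\in(0,1)$ with the following property. Let $E_0\subset\R^{n+1}$ be a measurable set which, near a point $X_0$, is one side of a real analytic hypersurface $\Sigma\ni X_0$. Then for all sufficiently small $r>0$ there is a set $E$ with
$$
E\triangle E_0\subset B_r(X_0)\setminus B_{\kappa r}(X_0),\qquad |E\triangle E_0|=O(r^{n+1+s}),
$$
such that $H_E=0$ on $\Sigma\cap B_{\kappa r}(X_0)$ and $E$ is the unique minimizer in $B_{\kappa r}(X_0)$ for its exterior datum.
\end{theorem}

On closed hypersurfaces the equation can be solved at all points at once.

\begin{theorem}\label{thm:closed}
Let $E_0\subset\R^{n+1}$ be a bounded open set with real analytic boundary $\Sigma$, let $f:\Sigma\to\R$ be analytic, and let $\varepsilon>0$. Then there are a $\tau>0$ and a set $E$ such that
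$$
E\triangle E_0\subset\{\tau\le\dist(\cdot,\Sigma)\le\varepsilon\}\qquad\text{and}\qquad H_E=f\ \text{ on }\Sigma .
$$
If $f=0$, then $E$ is the unique minimizer in every sufficiently small ball centered on $\Sigma$.
\end{theorem}

So ellipsoids, knotted analytic tori and all classical minimal surfaces are locally $s$-minimal, for every $s$. Applying Theorem \ref{thm:local} to the graphs of $0$ and of $f_1^2+\dots+f_m^2$, one also sees that two minimizers in the same small ball can be ordered in that ball and touch exactly along any given analytic subset of a hyperplane.

In both theorems $E$ arises from $E_0$ by adding and removing countably many thin layers. We claim nothing about the curvature of these layers. In Theorem \ref{thm:closed} it cannot vanish everywhere, as no compact $C^2$ boundary has $H_E\equiv0$ \cite{SV}. We neither use nor prove that nonlocal minimal surfaces are analytic.

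The closest earlier result is the theorem of Dipierro, Savin and Valdinoci \cite{DSV} that $\sigma$-harmonic functions, $0<\sigma<1$, are dense in $C^k(\overline{B_1})$; see also \cite{GSU}. They point out that their theorem fails for nonlocal minimal surfaces in a fixed ball because of the density estimates, and that the approximation error cannot be removed. It cannot even be removed for analytic functions on small balls. Indeed, by Poisson's formula a function that is $\sigma$-harmonic on an interval extends holomorphically to the upper half-plane, so $(1+x^2)^{-1}$ is not $\sigma$-harmonic on any interval, whatever exterior values one chooses. Thus the analogue of Theorem \ref{thm:local} is false for the fractional Laplacian, which is the linearization of $H_E$ at a half-space. In another direction, De Gaspari, Dipierro, Savin and Valdinoci \cite{DDSV} approximate strictly stable classical minimal surfaces by $s$-minimal ones for $s$ close to $1$.

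To prove the theorems we must write a given analytic function on $\Sigma$ exactly as a Riesz potential of distant sources. This is an exponentially ill-posed problem, and the density may only take the values $0$ and $\pm1$, with a prescribed sign on each side of $\Sigma$. We use that the potential of a source on a hyperplane is, up to a factor, a Caffarelli--Silvestre extension \cite{CS}. Hence we can solve a Dirichlet problem behind $\Sigma$, continue the solution through $\Sigma$ up to the hyperplane, and read off the source there. The sources are then replaced by thin layers with analytic boundaries. This causes an error that is small on the \emph{same} complex domain whose norm controls the size of the sources, so it can be removed by iteration. Several tools are borrowed: the parameter trick of Angenent \cite{Angenent}, the calibrations of Cabr\'e \cite{Cabre} and Pagliari \cite{Pagliari}, and contour shifts and Gaussian cut-offs as in analytic microlocal analysis \cite{Sjostrand}.

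Section \ref{sec:prelim} contains the contour shift, a criterion for minimality and the extension problem. The continuation estimate is proved in Section \ref{sec:essential}. We prove Theorem \ref{thm:local} in Section \ref{sec:local}, where the iteration appears in its simplest form. Section \ref{sec:closed} adds the frequency decomposition needed for Theorem \ref{thm:closed}.

\section{Preliminaries}\label{sec:prelim}

We write $X=(x,t)\in\R^n\times\R$. Real balls are denoted by $B_r(x)$ and complex balls by $\B_r(x)$, with the center omitted if it is $0$. We put $z^2=\sum z_i^2$ and $\|u\|_A=\sup_A|u|$, and use principal branches of powers. A holomorphic function is called \emph{real} if it is real at real points. By Vitali's theorem, a bounded sequence of holomorphic functions on one of the domains below converges locally uniformly as soon as it converges at the real points.

\subsection{Shifting Contours}

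For $\rho>0$ and $\zeta\in\B_\rho\subset\C^n$ put
\begin{equation}\label{eq:shift}
y_\zeta=y+\zeta\chi(y),\qquad \chi(y)=\Big(1-\frac{|y|}{4\rho}\Big)_+,\qquad y\in\R^n .
\end{equation}
Then $y_\zeta=y$ if $|y|\ge4\rho$, and $y_\zeta\in\B_{4\rho}$ otherwise. Moreover $|(y_\zeta-\zeta)-y|\le|y|/4$, so $\re(y_\zeta-\zeta)^2\ge|y|^2/2$. For real $\zeta$ the map $y\mapsto y_\zeta$ is bi-Lipschitz, with Jacobian $1+\zeta\cdot\nabla\chi$.

\begin{lemma}\label{lem:shift}
Let $a,b$ be bounded measurable functions on $\R^n$ that extend holomorphically to $\B_{4\rho}(x_0)$, and let $d$ be holomorphic on $\B_\rho(x_0)$. Assume that $|b|\le\delta/8$ and $|d-\delta|\le\delta/8$ wherever these functions are defined. Then
$$
F(x)=\int_{\R^n}a(y)\big(|x-y|^2+(d(x)+b(y))^2\big)^{-\lambda}dy
$$
extends holomorphically to $\B_\rho(x_0)$. For every $r\ge4\rho$ we have, with $C=C(n,s)$,
$$
\|F\|_{\B_\rho(x_0)}\le C\delta^{-1-s}\|a\|_{\B_{4\rho}(x_0)\cup B_r(x_0)}+Cr^{-1-s}\|a\|_{\R^n}.
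$$
\end{lemma}

\begin{proof}
Let $x_0=0$. For real $\zeta$ the substitution \eqref{eq:shift} gives
$$
F(\zeta)=\int a(y_\zeta)\big((y_\zeta-\zeta)^2+(d(\zeta)+b(y_\zeta))^2\big)^{-\lambda}(1+\zeta\cdot\nabla\chi)\,dy .
$$
For complex $\zeta$ the base of the power has real part at least $(|y|^2+\delta^2)/2$. So the integral is holomorphic in $\zeta$. Splitting it at $|y|=r$ gives the estimate.
\end{proof}

\begin{lemma}\label{lem:Hanalytic}
If $E$ is one side of an analytic hypersurface near a point, then $H_E$ is analytic on this hypersurface near that point.
\end{lemma}

\begin{proof}
Changing $E$ away from the point changes $H_E$ by an analytic function. So we may assume that $E$ is bounded and smooth, with outer normal $\nu$. By the divergence theorem,
$$
H_E(X)=\frac2s\int_{\partial E}\frac{(Y-X)\cdot\nu(Y)}{|X-Y|^{2\lambda}}\,d\sigma(Y).
$$
Near the point write $E=\{t<u(x)\}$ with $u(0)=0$ and $\nabla u(0)=0$. Only the graph over a small ball $B_{4\rho}$ matters, and it contributes a multiple of
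$$
\int_{B_{4\rho}}\frac{u(y)-u(x)-\nabla u(y)\cdot(y-x)}{(|x-y|^2+(u(x)-u(y))^2)^{\lambda}}\,dy .
$$
Put $x=\zeta$ and substitute \eqref{eq:shift}. The integrand becomes holomorphic in $\zeta\in\B_\rho$ and is bounded by the integrable function $C|y|^{1-s-n}$.
\end{proof}

\subsection{A Criterion for Minimality}

The next proof is the calibration argument of \cite{Cabre,Pagliari}, in which we keep the non-negative remainder.

\begin{lemma}\label{lem:min}
Let $E\cap B_1=\{t<u(x)\}\cap B_1$, where $u(0)=0$ and $\|u\|_{C^2(B_1)}\le1$. If $H_E=0$ on $\partial E\cap B_1$, then $E$ is the unique minimizer in $B_\kappa$ for all $\kappa\le\kappa_0(n,s)$.
\end{lemma}

\begin{proof}
Extend $u|_{B_{1/2}}$ to a function $u\in C^2_c(\R^n)$ of bounded norm. Put $\phi=t-u(x)$, $G=\{\phi<0\}$ and $H(x)=H_G(x,u(x))$. The function
$$
v(X)=2\int(\one_E-\one_G)(Y)|X-Y|^{-2\lambda}dY
$$
is Lipschitz on $B_{1/4}$, with a constant depending only on $n,s$. Since $H_E=0$ we have $H(x)=v(x,u(x))$ for $|x|<\kappa$, and hence $|H(x)-v(X)|\le C|\phi(X)|$ on $B_\kappa$.

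Let $F$ be a competitor of finite $s$-perimeter in $B_\kappa$. Put $\eta=\one_F-\one_E$ and $F'=(F\cap B_\kappa)\cup(G\setminus B_\kappa)$. With all perimeters taken in $B_\kappa$, the definition gives
$$
\Per_s(F)-\Per_s(E)=\Per_s(F')-\Per_s(G)-\int\eta v .
$$
Let $\omega(X,Y)=\operatorname{sign}(\phi(Y)-\phi(X))$. Then $|\one_G(X)-\one_G(Y)|=\omega\,(\one_G(X)-\one_G(Y))$. By invariance under vertical translations, $p.v.\int\omega(X,Y)|X-Y|^{-2\lambda}dY=H(x)$, and the principal value converges uniformly. Adding and subtracting $\omega\,(\one_{F'}(X)-\one_{F'}(Y))$ in the integrand, we get
$$
\Per_s(F')-\Per_s(G)=\int\eta H+2\iint_{X\in F',\ Y\notin F',\ \phi(Y)<\phi(X)}\frac{dX\,dY}{|X-Y|^{2\lambda}} .
$$
For $X\in F\setminus E$, all points $Y$ with $\kappa<|y|<2\kappa$ and $0<\phi(Y)<\phi(X)$ occur in the double integral. They contribute at least $c\kappa^{-1-s}\phi(X)$. The same holds symmetrically for points of $E\setminus F$. Therefore
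$$
\Per_s(F)-\Per_s(E)\ge(c\kappa^{-1-s}-C)\int_{E\triangle F}|\phi| . \qedhere
$$
\end{proof}

\subsection{The Extension Problem}

Let $\mathcal LU=\operatorname{div}(t^{-s}\nabla U)$ for $t>0$ and
$$
\Pois\varphi(x,t)=\gamma\,t^{1+s}\int_{\R^n}\varphi(y)(|x-y|^2+t^2)^{-\lambda}dy,
$$
where $\gamma$ is chosen so that $\Pois1=1$. This is the extension of \cite{CS} for $(-\Delta)^{(1+s)/2}$. We have $\mathcal L\Pois\varphi=0$, and $\Pois\varphi$ takes the boundary value $\varphi$ at every point of continuity of $\varphi$. Solutions of $\mathcal LU=0$ are analytic in $t>0$.

\section{The Essential Continuation Estimate}\label{sec:essential}

The following proposition turns analytic values on an almost flat graph into a source on the hyperplane $\{t=0\}$ below it.

\begin{proposition}\label{prop:cont}
For every $R\ge1$ there are positive constants $L(R)\geq R$, $\beta(R)$ and $C(R)$, depending otherwise only on $n,s$, with the following property. Let $\delta>0$, and let $d,k$ be real holomorphic functions on $\B_{L\delta}(x_0)$ with
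$$
d(x_0)=\delta,\qquad|\nabla d|\le\beta,\qquad|k|\le M .
$$
Let $U$ solve $\mathcal LU=0$ in $\{|x-x_0|<L\delta,\ d(x)<t<L\delta\}$, with $|U|\le M$ and continuous boundary values $U(x,d(x))=k(x)$.

Then $U$ extends to a solution on $B_{R\delta}(x_0)\times(0,2\delta]$ that is continuous up to $t=0$. The function $\varphi=U(\cdot,0)$ extends holomorphically to $\B_{R\delta}(x_0)$, and both extensions are bounded by $CM$.
\end{proposition}

\begin{proof}
We may assume $x_0=0$ and $\delta=M=1$. Put $\rho=R+4n$. We choose $L$ to be a large multiple of $\rho$, and then $\beta L$ small. In particular $|d-1|\le1/10$.

We first show that $u_0=U(\cdot,2)$ and $u_1=\partial_tU(\cdot,2)$ extend to bounded holomorphic functions on $\B_\rho$. Let $Q=\{|x|<L/2,\ d(x)<t<L/2\}$. By the boundary Schauder estimates, $\|U\|_{H^1(Q)}\le C$. Choose $\chi\in C_c^\infty(B_{L/2}\times(-L/2,L/2),[0,1])$ with $\chi=1$ for $|x|,|t|\le L/4$ and $|\nabla\chi|\le C/L$. Choose a smooth $\psi(t)$ equal to $1$ for $t\le3/2$ and to $0$ for $t\ge7/4$. For $\zeta\in\B_\rho$ put
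$$
\Psi_\zeta(x,t)=\big(x+\zeta\chi,\ t_\zeta\big),\qquad t_\zeta=t+\psi(t)\big(d(x+\zeta\chi)-d(x)\big).
$$
Then $|D\Psi_\zeta-I|+|t_\zeta-t|\le C(n)(\rho/L+\beta\rho)$. So the matrix
$$
A_\zeta=(t_\zeta/t)^{-s}\det(D\Psi_\zeta)\,D\Psi_\zeta^{-1}D\Psi_\zeta^{-T}
$$
is holomorphic in $\zeta$ and satisfies $|A_\zeta-I|\le1/2$ on $Q$. By the Lax--Milgram theorem, the problem
$$
\operatorname{div}(t^{-s}A_\zeta\nabla v_\zeta)=0\ \text{ in }Q,\qquad v_\zeta-U-\big(k(x+\zeta\chi)-k(x)\big)\in H^1_0(Q)
$$
has a unique solution. It is a bounded holomorphic function of $\zeta$ with values in $H^1(Q)$.

For real $\zeta$, the map $\Psi_\zeta$ is a diffeomorphism of $\overline Q$. It preserves the graph of $d$ and fixes the rest of $\partial Q$. Hence $v_\zeta=U\circ\Psi_\zeta$. Near $(0,2)$ we have $\Psi_\zeta(x,t)=(x+\zeta,t)$ and $A_\zeta=I$. By interior estimates, $v_\zeta(0,2)$ and $\partial_tv_\zeta(0,2)$ are the desired extensions of $u_0$ and $u_1$.

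Now we solve the Cauchy problem from $t=2$ downwards. Let $a_0=1$, $b_0(t)=\int_2^t(\tau/2)^sd\tau$, and $a_{j+1}=\mathcal Ia_j$, $b_{j+1}=\mathcal Ib_j$, where
$$
\mathcal Ia(t)=\int_t^2\int_\tau^2(\tau/\sigma)^sa(\sigma)\,d\sigma\,d\tau .
$$
Then $t^s(t^{-s}(\mathcal Ia)')'=a$, and $|a_j|+|b_j|\le3\cdot4^j/(2j)!$ on $[0,2]$. Cauchy's estimates give $|\Delta^ju_i|\le C(2j)!\,16^{-j}$ on $\B_R$. Hence
$$
\sum_{j\geq0}(-1)^j\big(a_j(t)\Delta^ju_0(z)+b_j(t)\Delta^ju_1(z)\big)
$$
converges uniformly on $\B_R\times[0,2]$ to a function bounded by $C$. It solves the equation and has the Cauchy data $u_0,u_1$ at $t=2$. Gluing it to $U|_{t\geq2}$ gives a weak, hence analytic, solution. So it coincides with $U$ for $d(x)<t\le2$.
\end{proof}

Extensions obtained from different points $x_0$ or different values of $R$ agree, since they are analytic continuations along vertical lines.

\section{Proof of the Theorem for Germs}\label{sec:local}

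\subsection{Sources on a Hyperplane}

Put $R_1=L(1)$, $R_2=4R_1$ and $R_3=L(R_2)$, where we may assume $R_3\geq R_2$. Let $\alpha>0$ be small in terms of these numbers and $n,s$. We first consider the graph of a real holomorphic function $g$ on $\B_4\subset\C^n$ with
\begin{equation}\label{eq:model}
g(0)=0,\qquad\nabla g(0)=0,\qquad|D^2g+\alpha I|\le\alpha/10 .
\end{equation}
An inversion will reduce the general case to this one.

For $c\in[\frac12,1]$ let $d_c=g+\alpha c$ be the height of the graph above the hyperplane $t=-\alpha c$, and let $\Omega_c=\{x\in B_4:d_c(x)>0\}$. This set is convex, and $B_{9/10}\subset\Omega_c\subset B_{3/2}$. Since $|\nabla d_c|\le5\alpha$ and $d_c$ is concave,
\begin{equation}\label{eq:dist}
\tfrac13\alpha\dist(x,\partial\Omega_c)\le d_c(x)\le5\alpha\dist(x,\partial\Omega_c)\qquad\text{on }\Omega_c .
\end{equation}
For $R\le R_3$ we define
$$
D_c(R)=\bigcup_{x\in\Omega_c}\B_{Rd_c(x)}(x)\subset\B_2,\qquad D_c=D_c(R_1).
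$$
These domains are convex, and $\overline{D_c}\subset D_{c'}$ for $c<c'$. Holomorphic extensions of a function on $\Omega_c$ to the individual balls fit together, because two such balls that meet have a convex intersection containing real points. For a function on $\R^n$, norms over $D_c(R)$ refer to the extension of its restriction to $\Omega_c$. Finally, put
$$
T_c\varphi(x)=\Pois\varphi(x,d_c(x)),\qquad x\in\Omega_c .
$$

\begin{lemma}\label{lem:solve}
Let $k$ be real, bounded and holomorphic on $D_c(R_3)$. Then there is a function $S_ck$, vanishing outside $\Omega_c$, such that $T_cS_ck=k$ and
$$
\|S_ck\|_{\R^n}\le C\|k\|_{D_c},\qquad\|S_ck\|_{D_c(R_2)}\le C\|k\|_{D_c(R_3)},\qquad C=C(n,s).
$$
\end{lemma}

\begin{proof}
Remove from the half-space $\{t>0\}$ the lens $\{x\in\Omega_c,\ t\le d_c(x)\}$. By \eqref{eq:dist}, $\Pois\one_{\Omega_c}$ is bounded from below by a positive constant on the graph of $d_c$ over $\Omega_c$. So Perron's method gives a solution of $\mathcal LU=0$ in the remaining domain with $U=k$ on this graph and
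$$
|U|\le\|k\|_{\Omega_c}\min\{1,C\Pois\one_{\Omega_c}\}.
$$
Apply Proposition \ref{prop:cont} at every $x_0\in\Omega_c$, with $R=1$ and with $R=R_2$. It extends $U$ to a bounded solution on the whole half-space. Its boundary values $\varphi=:S_ck$ are attained continuously off $\partial\Omega_c$, vanish outside $\overline{\Omega_c}$, and satisfy the two estimates.

Let $O$ be an open neighborhood of $\partial\Omega_c$ in $\R^n$. The function $\Pois(|y|^{1/2})$ tends to infinity at infinity, so the maximum principle gives
$$
|U-\Pois\varphi|\le2\|U\|_{L^\infty}\Pois\one_O+\varepsilon\Pois(|y|^{1/2})
$$
for all $\varepsilon>0$. Letting $\varepsilon$ and $|O|$ tend to $0$ we get $U=\Pois\varphi$, and thus $T_c\varphi=k$.
\end{proof}

The hyperplane lies below the graph over $\Omega_c$ and above it elsewhere. So a source can only be realized by changing a set if it has opposite signs in these two regions. We arrange this by adding a source that is invisible from the graph.

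\begin{lemma}\label{lem:invisible}
If $\alpha$ is small enough, there is a function $\varphi_c^*$ with $T_c\varphi_c^*=0$ such that
$$
\varphi_c^*=-\one_{B_3}\text{ outside }\Omega_c,\qquad\varphi_c^*\ge\alpha^{1+s}/C\text{ on }\Omega_c,\qquad\|\varphi_c^*\|_{D_c(R_2)}\le C,
$$
where $C=C(n,s)$.
\end{lemma}

\begin{proof}
Let $k=T_c\one_{B_3\setminus\Omega_c}$. Fix $x_0\in\Omega_c$ and put $\delta=d_c(x_0)$ and $\varrho=\dist(x_0,\partial\Omega_c)$. By convexity, $B_3\setminus\Omega_c$ contains a ball of radius $\varrho/2$ within distance $2\varrho$ of $x_0$. With \eqref{eq:dist} this shows that $k(x_0)$ is comparable to $(\delta/\varrho)^{1+s}$, and hence to $\alpha^{1+s}$.

Let $r=\alpha^{-1/2}\delta$, $z\in\B_r(x_0)$ and $y\notin\Omega_c$. Up to factors $1+O(\alpha^{1/2})$, the quantities $d_c(z)$ and $(z-y)^2+d_c(z)^2$ equal their values at $z=x_0$. So $k$ is holomorphic on $\B_r(x_0)$, and $|k-k(x_0)|\le C\alpha^{3/2+s}$ there. Apply Lemma \ref{lem:shift} with $a=k\one_{\Omega_c}-k(x_0)$, $b=0$, $\rho=R_3\delta$ and this $r$. As $T_c1=1$, we obtain
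$$
\|k-T_c(k\one_{\Omega_c})\|_{D_c(R_3)}\le C\alpha^{3/2+s}.
$$
By Lemma \ref{lem:solve}, the function
$$
\varphi_c^*=k\one_{\Omega_c}+S_c\big(k-T_c(k\one_{\Omega_c})\big)-\one_{B_3\setminus\Omega_c}
$$
has all the required properties for small $\alpha$.
\end{proof}

From now on $\alpha=\alpha(n,s)$ is fixed.

\subsection{From Sources to Sets}

Let $w$ be a real holomorphic function on $\B_4\subset\C^{n+1}$ with $|w-1|\le1/2$. A \emph{pair} $A$ consists of open sets $A^-\subset\{t<g(x)\}$ and $A^+\subset\{t>g(x)\}$. Its potential is
$$
V_A(x)=\int(\one_{A^-}-\one_{A^+})(Y)\,w(Y)\,|(x,g(x))-Y|^{-2\lambda}dY .
$$

\begin{lemma}\label{lem:step}
There are $\varepsilon_0,C>0$, depending only on $n,s$, with the following property. Let $\frac12\le c''<c'\le1$ and $\eta>0$. Let $h$ be real and holomorphic on $D_{c'}$, with $M:=\|h\|_{D_{c'}}\le\varepsilon_0(c'-c'')$. Then there is a pair $A$ in $B_3\times(-\alpha c',-\alpha c'')$, of volume at most $CM$, such that $V_A$ is holomorphic on $D_{c''}$ and $\|V_A-h\|_{D_{c''}}\le\eta$.
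\end{lemma}

\begin{proof}
We may assume $M>0$. Put $\ell=(c'-c'')/3$. By the Oka--Weil theorem for convex sets, there is a real polynomial $p$ with $|p-h|\le\min\{\eta/2,M\}$ on $D_{c''+2\ell}$. For $c\in[c''+\ell,c''+2\ell]$ let
$$
\varphi_c=S_c(\gamma d_c^{1+s}p)+C_0M\varphi_c^*,\qquad q_c=\varphi_c/w(\cdot,-\alpha c).
$$
If $C_0=C_0(n,s)$ is large, then $q_c>0$ on $\Omega_c$, $q_c<0$ on $B_3\setminus\Omega_c$, and $\|q_c\|_{\R^n}\le CM$. Moreover, $\|q_c\|_{D_c(R_2)}$ is bounded uniformly in $c$. This last bound depends on $p$, which will do no harm. By construction,
\begin{equation}\label{eq:exact}
\int\varphi_c(y)(|x-y|^2+d_c(x)^2)^{-\lambda}dy=p(x)\qquad\text{on }\Omega_c .
\end{equation}

Let $N$ be large. For each of the values $c=c''+\ell+i\ell/N$, $i=1,\dots,N$, take the region between the graphs $t=-\alpha c$ and $t=-\alpha c-q_c(y)/N$. Its part over $\Omega_c$ lies below the graph of $g$, and we put it into $A^-$. Its part over $B_3\setminus\overline{\Omega_c}$ lies above the graph, and we put it into $A^+$. These layers have thickness at most $CM/N$, while the hyperplanes are $\alpha\ell/N$ apart. So for small $\varepsilon_0$ they are disjoint and lie in the required slab. Their total volume is at most $CM$.

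The layer with parameter $c$ contributes to $V_A(x)$ the term
$$
\frac1N\int_0^1\!\!\int_{B_3}\frac{q_c(y)\,w\big(y,-\alpha c-uq_c(y)/N\big)}{\big(|x-y|^2+(d_c(x)+uq_c(y)/N)^2\big)^{\lambda}}\,dy\,du .
$$
For $x_0\in\Omega_{c''+\ell/2}$ we have $\delta:=d_c(x_0)\ge\alpha\ell/2$. Apply Lemma \ref{lem:shift} with $\rho=R_1\delta$ and $b=uq_c/N$. It shows that $V_A$ is holomorphic and bounded on $D_{c''+\ell/2}$, uniformly for large $N$. At real points of this domain each term equals $p(x)/N+O(N^{-2})$ by \eqref{eq:exact}. By Vitali's theorem, $V_A\to p$ uniformly on $D_{c''}$ as $N\to\infty$.
\end{proof}

\begin{proposition}\label{prop:exact}
Let $h$ be real and holomorphic on $\B_2$, with $M:=\|h\|_{\B_2}\le\varepsilon_0/4$. Then there is a pair $A$ in $B_3\times(-\alpha,-\alpha/2)$, of volume at most $CM$, with $V_A=h$ on $\Omega_{1/2}$.
\end{proposition}

\begin{proof}
Let $M>0$, $c_j=\frac12+2^{-j-1}$ and $h_0=h$. Suppose that
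$$
\|h_j\|_{D_{c_j}}\le2^{-j}M\le\varepsilon_0(c_j-c_{j+1}).
$$
Lemma \ref{lem:step} gives a pair $A_j$ in $B_3\times(-\alpha c_j,-\alpha c_{j+1})$ such that $h_{j+1}=h_j-V_{A_j}$ satisfies the same estimate with $j+1$ in place of $j$. The pairs $A_j$ are disjoint and lie at a positive distance from each point $(x,g(x))$ with $x\in\Omega_{1/2}$. Their union therefore has the potential $\sum_jV_{A_j}=h$ on $\Omega_{1/2}$.
\end{proof}

\subsection{Conclusion of the Proof of Theorem \ref{thm:local}}

We may assume that $X_0=0$ and that $E_0=\{t<u(x)\}$ near $0$, with $u(0)=0$ and $\nabla u(0)=0$. Let $E_r=E_0/r$. As $r\to0$, the functions $u(rx)/r$ tend to $0$ on every complex ball. By scaling and Lemma \ref{lem:Hanalytic}, $H_{E_r}$ is holomorphic and of size $O(r^s)$ on their complex graphs over $\B_6$.

Let $Z=(0,-2/\alpha)$ and consider the inversion
$$
\iota(X)=Z+m(X)(X-Z),\qquad m(X)=\frac{4}{\alpha^2(X-Z)^2}.
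$$
On $\B_5$ we have $m=1+O(\alpha)$, and $\iota$ is close to the reflection in $\{t=0\}$. It fixes $0$ and maps this hyperplane to a sphere, whose part near $0$ is the graph of $\sqrt{\alpha^{-2}-x^2}-\alpha^{-1}$. So for small $r$ the implicit function theorem shows that, in $B_4\times(-1,1)$, the set $\iota(E_r)$ is the region above the graph of a function $g$ satisfying \eqref{eq:model}.

The Jacobian of $\iota$ has modulus $m^{n+1}$, and $|\iota X-\iota Y|^2=m(X)m(Y)|X-Y|^2$. Take $w=m^{n+1-\lambda}$. For a pair $A$ as in Proposition \ref{prop:exact}, put $E=(E_r\cup\iota A^-)\setminus\iota A^+$. For $X=(x,g(x))$ with $x\in\Omega_{1/2}$ we then have
$$
H_E(\iota X)=H_{E_r}(\iota X)-2m(X)^{-\lambda}V_A(x).
$$
For small $r$, Proposition \ref{prop:exact} applies to $h(x)=\frac12m(X)^\lambda H_{E_r}(\iota X)$. We obtain a set $E$ with
$$
E\triangle E_r\subset B_4\setminus B_{\alpha/4},\qquad|E\triangle E_r|=O(r^s),\qquad H_E=0\ \text{ on }\partial E\cap B_{\alpha/4}.
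$$
By Lemma \ref{lem:min}, $E$ is the unique minimizer in $B_{\kappa_0\alpha/4}$. Scaling back and replacing $r$ by $r/4$ proves the theorem. \qed

\section{Proof of the Theorem for Closed Hypersurfaces}\label{sec:closed}

The layers of Section \ref{sec:local} come arbitrarily close to $\Sigma$ along the rim of the lens, so they cannot be patched together. We now use shells parallel to $\Sigma$ and treat high and low frequencies separately.

\subsection{Tubes and Shells}

Let $\Sigma^\C\subset\C^{n+1}$ be a complexification of $\Sigma$. Put $\Sigma_\rho=\{Z\in\Sigma^\C:|\im Z|<\rho\}$ and $\|\cdot\|_\rho=\|\cdot\|_{\Sigma_\rho}$ for $\rho\le\rho_0$, where $\rho_0=\rho_0(\Sigma)$ is small. The outer normal $\nu$ and the Jacobian $w(Y,t)$ of $(Y,t)\mapsto Y+t\nu(Y)$ are holomorphic for $Y\in\Sigma_{\rho_0}$ and $|t|<\rho_0$, with $|w-1|\le1/2$. As $|\im Z|^2$ is strictly plurisubharmonic, the tubes $\Sigma_\rho$ are Stein.

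Let $e_j$ be a real orthonormal basis of $L^2(\Sigma)$ with $-\Delta_\Sigma e_j=\xi_j^2e_j$ and $0\le\xi_j\nearrow\infty$. We use three standard facts, in which $\Lambda=\Lambda(\Sigma)\geq1$.

\begin{enumerate}
\item[(a)] We have $\|e_j\|_\rho\le C_\rho e^{\Lambda\rho\xi_j}$ and $|\langle h,e_j\rangle|\le Ce^{-\rho\xi_j/\Lambda}\|h\|_\rho$. Moreover, $\sum_je^{-a\xi_j}<\infty$ for all $a>0$.
\item[(b)] If $\rho<\rho'<\rho_0/(2\Lambda^2)$, then every holomorphic function on $\Sigma_{\rho'}$ is a uniform limit on $\Sigma_\rho$ of finite linear combinations of the $e_j$.
\item[(c)] For every smooth, bounded, $\bar\partial$-closed $(0,1)$-form $\omega$ on $\Sigma_{2\rho}$ there is a solution of $\bar\partial u=\omega$ with $\|u\|_\rho\le C_\rho\|\omega\|_{2\rho}$.
\end{enumerate}

The first estimate in (a) is the interior analytic estimate, on balls of radius $C\rho$, for the harmonic function $e^{\xi_jt}e_j$ on $\Sigma\times\R$. The second follows from $|\Delta_\Sigma^ih|\le(Ci/\rho)^{2i}\|h\|_\rho$ by optimizing in $i$, and the sum converges by Weyl's law. Sharp forms of these estimates go back to \cite{BdM}. For (b), approximate first by holomorphic functions on $\Sigma_{\rho_0}$, using Runge's theorem for sublevel sets of a plurisubharmonic exhaustion \cite[Theorem 5.2.8]{Hormander}, and then use (a). Fact (c) follows from H\"ormander's $L^2$ estimates \cite[Chapters IV and V]{Hormander} and interior estimates. Real data give real approximations and solutions if we average $u(Z)$ with $\overline{u(\bar Z)}$.

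For a set $J$ of heights and a density $\theta$ we write
$$
K(Z,Y,t)=\big((Z-Y-t\nu(Y))^2\big)^{-\lambda},\qquad V_J[\theta](X)=\int_\Sigma\int_J\theta(Y,t)K(X,Y,t)\,dt\,d\sigma(Y).
$$
For a set $A\subset\R^{n+1}$ we now put $V_A(X)=\int_A|X-Y|^{-2\lambda}dY$.

\begin{lemma}\label{lem:shift2}
Let $10\rho\le\rho_0$ and $X_0\in\Sigma$. Let $\mathcal V\subset\{t\in\C:\tau<|t|<\rho_0,\ |\im t|<|\re t|/10\}$ be open. Let $m_Y$ be linear functionals of norm at most $M$ on the bounded holomorphic functions on $\mathcal V$. Assume that they depend measurably on $Y\in\Sigma$ and holomorphically on $Y\in\Sigma^\C\cap\B_{10\rho}(X_0)$. Then
$$
F(X)=\int_\Sigma m_Y[K(X,Y,\cdot)]\,d\sigma(Y)
$$
extends holomorphically to $\Sigma^\C\cap\B_{2\rho}(X_0)$, with $|F|\le C\tau^{-1-s}M$. If the assumptions hold on all of $\Sigma_{10\rho}$, the conclusion holds on $\Sigma_\rho$.
\end{lemma}

\begin{proof}
Write $\Sigma^\C$ as a graph over the tangent plane at $X_0$. We do this on a ball of fixed radius, much larger than $\rho_0$, on which the slope is at most a small $\epsilon$. The rest of $\Sigma$ contributes a bounded holomorphic function.

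In the chart use the substitution \eqref{eq:shift} with $2\rho$ in place of $\rho$. If $Z$ and $Y$ lie over $\zeta$ and $y_\zeta$, then
$$
Z-Y-t\nu(Y)=(\zeta-y_\zeta,\pm t)+O(\epsilon)(|y|+|t|).
$$
The square of this vector has real part at least $(|y|^2+|t|^2)/4$, and we conclude as in Lemma \ref{lem:shift}. For the last statement, note that every $Z\in\Sigma_\rho$ lies within $3\rho/2$ of the point of $\Sigma$ nearest to $\re Z$.
\end{proof}

A \emph{shell} is a set $\{Y+t\nu(Y):Y\in\Sigma,\ t_0<t<t_0+q(Y)\}$ with $q>0$ analytic. The values of $t$ that occur are its \emph{heights}.

\begin{lemma}\label{lem:shells}
Let $20\rho\le\rho_0$, and let $J$ be a finite union of intervals with closure in $\{0<|t|<\rho_0\}$. Let $\theta$ be real, bounded, Lipschitz in $t\in J$ and holomorphic in $Y\in\Sigma_{20\rho}$. Assume $0<\theta\le m\le\frac14$ on $\Sigma\times J$.

Then $V_J[\theta]$ is a limit in $\|\cdot\|_\rho$ of potentials $V_A$. Here each $A$ is a finite union of disjoint shells whose heights lie in finitely many subintervals of $J$ of total length at most $2m|J|$.
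\end{lemma}

\begin{proof}
Divide $J$ into short intervals with endpoints $t_i$ and $t_i+\epsilon_i$. Take the shells with lower height $t_i$ and thickness $q_i=\epsilon_i\theta(\cdot,t_i)/w(\cdot,t_i)$, which is at most $2m\epsilon_i$ on $\Sigma$. Then $V_A$ has the form in Lemma \ref{lem:shift2}, with
$$
m_Y[F]=\sum_i\int_{t_i}^{t_i+q_i(Y)}F(t)w(Y,t)\,dt .
$$
So $V_A$ stays bounded on $\Sigma_{2\rho}$ as $\max\epsilon_i\to0$. On $\Sigma$ it converges to $V_J[\theta]$ as a Riemann sum. Vitali's theorem gives the claim.
\end{proof}

Functions that are holomorphic on a fixed tube can be approximated by sources very close to $\Sigma$.

\begin{lemma}\label{lem:low}
Fix $\rho_1\le\rho_0$. Let $q$ be real and holomorphic with $\|q\|_{\rho_1}\le M$, $M>0$. Let $J_\pm\subset\pm[\tau,2\tau]$ have measure at least $\tau/2$, and put
$$
\theta_+=\gamma t^{1+s}\frac{q(Y)+2M}{|J_+|},\qquad\theta_-=\gamma|t|^{1+s}\frac{2M}{|J_-|}.
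$$
Then $0<\theta_\pm\le C\tau^sM$ on $\Sigma\times J_\pm$, and
$$
\|V_{J_+}[\theta_+]-V_{J_-}[\theta_-]-q\|_{\rho_1/20}\le o(1)M
$$
as $\tau\to0$, uniformly in $q$ and $J_\pm$.
\end{lemma}

\begin{proof}
The kernels $\gamma|t|^{1+s}K(X,Y,t)$ form an approximate identity on $\Sigma$ as $t\to0$. So the difference is $o(1)M$ on $\Sigma$. By Lemma \ref{lem:shift2} it is bounded by $CM$ on $\Sigma_{\rho_1/10}$. Now use Vitali's theorem.
\end{proof}

\subsection{High Frequencies}

The point of the next proposition is that $C_1$ does not depend on $R$. It is also important that $J$ may have gaps, because some heights will already be occupied by earlier shells.

\begin{proposition}\label{prop:high}
There is a $C_1=C_1(\Sigma,s)\geq1$ with the following property. Let $R\ge1$, let $\delta>0$ be small in terms of $R,\Sigma,s$, and put $I=[\delta,\delta+\delta^{5/4}]$. For every $j$ and every measurable $J\subset I$ with $|J|\ge|I|/2$ there is a real function $\theta_j(Y,t)$, polynomial in $t$ and bounded and holomorphic in $Y\in\Sigma_{20R\delta}$, such that
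$$
\|\theta_j\|_{\Sigma\times I}+\|e_j-V_J[\theta_j]\|_{R\delta}\le Ce^{C_1\delta\xi_j}.
$$
The constant $C$ may depend on $R$ and $\delta$, but not on $j$ and $J$.
\end{proposition}

\begin{proof}
Put $\mu=1+\delta\xi_j$, $\ell=\delta^{3/4}$ and $R'=4L(100R)+4L(1)$, so that $R'\delta\ll\ell$. With $C$ as in the statement, we call a quantity
\begin{itemize}
\item \emph{moderate} if it is at most $Ce^{a\mu}$ with $a=a(\Sigma,s)$,
\item \emph{controlled} if it is at most $Ce^{a\mu}$ with $a=a(\Sigma,s,R)$,
\item \emph{negligible} if it is at most $Ce^{-a\mu}$, where $a=a(\Sigma,s,R,\delta)\to\infty$ as $\delta\to0$.
\end{itemize}
The product of a controlled and a negligible quantity is negligible, and negligible quantities are moderate for small $\delta$. By (a), $e_j$ is moderate on $\Sigma_{4L(1)\delta}$ and controlled on $\Sigma_{R'\delta}$. We must show that the left-hand side of the estimate is moderate.

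\emph{Step 1: Localization.} For $Q\subset\R^{n+1}$ and $N=\mu\delta^{-7/4}$ let
$$
G_Q(Z)=(N/\pi)^{\frac{n+1}2}\int_Qe^{-N(Z-Y)^2}dY .
$$
Then $G_Q+G_{Q^c}=1$ and $|G_Q(Z)|\le C\exp\big(N|\im Z|^2-\frac N2\dist(\re Z,Q)^2\big)$. We have $N(R'\delta)^2\le\mu$ and $N\ell^2=\mu\delta^{-1/4}$. So on $\Sigma_{R'\delta}$ the function $G_Q$ is moderate, and it is negligible where $\dist(\re Z,Q)\ge\ell$.

Divide the $2\ell$-neighborhood of $\Sigma$ into finitely many sets $Q$, each contained in a ball of radius $3\ell$ centered on $\Sigma$. Then $e_j-\sum_Qe_jG_Q$ is negligible on $\Sigma_{R\delta}$. By linearity it suffices to treat one function $h=e_jG_Q$, and we may assume $0\in\Sigma$ and $Q\subset B_{3\ell}$. On $\Sigma_{R'\delta}$ the function $h$ is negligible where $|Z|\ge5\ell$.

\emph{Step 2: A source on a hyperplane.} Near $0$ write $\Sigma=\{t=g(x)\}$ with $\nu(0)=(0,-1)$, and put $d=\delta+g$. On $\B_{30\ell}$ we have $d=\delta+O(\delta^{3/2})$ and $|\nabla d|=O(\ell)$. Let $k(x)=\gamma d(x)^{1+s}h(x,g(x))$. Solve $\mathcal LU=0$ in $\{|x|<20\ell,\ d(x)<t<\ell\}$ with $U(x,t)=k(x)$ on the whole boundary. By the maximum principle, $U$ is moderate.

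Apply Proposition \ref{prop:cont} at all $x_0\in B_{19\ell}$. With the parameter $1$ it shows that $U$ extends to a moderate solution on $B_{19\ell}\times(0,\ell)$, with moderate boundary values $\varphi$. With the parameter $100R$ it shows that $\varphi$ is holomorphic and controlled on the complex $90R\delta$-neighborhood of $B_{19\ell}$. It also shows that $\varphi$ is moderate on the part of this neighborhood where $|z|\ge6\ell$, since $k$ is negligible on the balls used there.

Let
$$
S(X)=\int_{B_{18\ell}}\varphi(y)|X-(y,-\delta)|^{-2\lambda}dy,\qquad W=U-\Pois(\varphi\one_{B_{18\ell}}).
$$
At $X=(x,g(x))$ we have $\gamma d^{1+s}(h-S)=W(x,d(x))$. The function $W$ is a moderate solution vanishing on $B_{18\ell}\times\{0\}$. The equation and this boundary condition are invariant under translations in $x$. Iterating Caccioppoli's inequality on nested half-balls therefore gives, for $|x_0|\le17\ell$ and all multiindices $\beta$,
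$$
\|\partial_x^\beta W\|_{L^2(B^+_{\ell/2}(x_0,0);\,t^{-s})}\le(C(n,s)|\beta|/\ell)^{|\beta|}\,\|W\|_{L^2(B^+_\ell(x_0,0);\,t^{-s})}.
$$
Each $\partial_x^\beta W$ is a solution. By interior analytic estimates, $\partial_x^\beta W(x_0,\cdot)$ extends holomorphically to $|t-\delta|<c\delta$ with $c=c(n,s)$, and is bounded there by $C_\delta$ times the left-hand side. Summing the Taylor series in $x$, we see that $W$ is holomorphic and moderate for $|x-x_0|<c\ell$ and $|t-\delta|<c\delta$. Hence
\begin{equation}\label{eq:hS}
h-S\ \text{ is holomorphic and moderate on }\Sigma_{R\delta}\cap\B_{16\ell}.
\end{equation}

In normal coordinates the hyperplane $t=-\delta$ consists of the points $Y+b(Y)\nu(Y)$. For $Y=(x,g(x))$ this point lies over $y=x+d\nabla g$, and $b=d\sqrt{1+(\nabla g)^2}=\delta+O(\delta^{3/2})$. So
$$
S(X)=\int_\Sigma a(Y)K(X,Y,b(Y))\,d\sigma(Y),
$$
where $a$ is moderate on $\Sigma$ and supported in $B_{19\ell}$. On $\mathcal N=\Sigma_{40R\delta}\cap\B_{17\ell}$ the function $a$ is holomorphic and controlled, and it is moderate where $|Y|\ge7\ell$.

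\emph{Step 3: Moving the source to the heights in $J$.} Let $p_0,\dots,p_D$, with $D=\lceil\mu\rceil$, be the orthonormal polynomials of $L^2(J)$. Put $\Pi(t,t')=\sum_ip_i(t)p_i(t')$. Each $p_i$ is bounded by $(2/|J|)^{1/2}$ on a subset of $I$ of measure at least $|I|/4$. By the Remez inequality \cite[Section 5.1]{BE}, it is then bounded by $C_\delta C_0^D$ on the disc $|t-\delta|\le|I|$, with an absolute constant $C_0$. So $\Pi$ is moderate on the product of two such discs.

Let $\mathcal V=\{|t-\delta|<\delta/20\}$. A holomorphic function $F$ on $\mathcal V$ differs from its Taylor polynomial of degree $D$ by at most $2(20\delta^{1/4})^D\|F\|_{\mathcal V}$ on the smaller disc, and $\Pi$ reproduces this polynomial. Therefore, for $Y\in\mathcal N$, the functional
\begin{equation}\label{eq:transfer}
F\mapsto F(b(Y))-\int_J\Pi(t,b(Y))F(t)\,dt\quad\text{ has negligible norm.}
\end{equation}

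Let $\chi=G_{B_{9\ell}}$. On $\mathcal N$, the function $1-\chi$ is negligible for $|Y|\le8\ell$, and $\chi$ is negligible for $|Y|\ge11\ell$. Put
$$
\theta^0(Y,t)=\chi(Y)a(Y)\Pi(t,b(Y)),\qquad Y\in\mathcal N .
$$
Choose a smooth radial cut-off $\psi(Y)$ equal to $1$ for $|Y|\le12\ell$ and to $0$ for $|Y|\ge13\ell$. The form $\theta^0\bar\partial\psi$ is negligible for $t\in I$. Applying (c) to the coefficient of each $p_i(t)$, we find a negligible $u$ such that $\theta=\psi\theta^0-u$ is real and holomorphic on $\Sigma_{20R\delta}$. For $t\in I$, the function $\theta$ is moderate on $\Sigma$ and negligible for $|Y|\ge11\ell$, and $\theta-\theta^0$ is negligible for $|Y|<17\ell$.

\emph{Step 4: The error.} We apply Lemma \ref{lem:shift2} with $\rho=R\delta$ at each $X_0\in\Sigma$. If $|X_0|\ge14\ell$, it shows that $V_J[\theta]$ is moderate near $X_0$, and $h$ is negligible there.

If $|X_0|<14\ell$, we apply it to $S-V_J[\theta]$, that is, to $m_Y[F]=aF(b)-\int_J\theta F\,dt$. For real $Y$ this functional is moderate. For complex $Y$ near $X_0$ we write
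$$
m_Y[F]=(1-\chi)aF(b)+\chi a\Big(F(b)-\int_J\Pi(t,b)F\,dt\Big)+\int_J(\theta^0-\theta)F\,dt .
$$
The last two terms are negligible by \eqref{eq:transfer} and Step 3. The first is negligible for $|Y|\le8\ell$ and moderate for $|Y|\ge7\ell$. So $S-V_J[\theta]$ is moderate near $X_0$. Together with \eqref{eq:hS}, this shows that $h-V_J[\theta]$ is moderate on $\Sigma_{R\delta}$.
\end{proof}

\subsection{Conclusion of the Proof of Theorem \ref{thm:closed}}

By Lemma \ref{lem:Hanalytic}, $h_0=\frac12(H_{E_0}-f)$ is bounded and holomorphic on some $\Sigma_{\rho_1}$, and we may assume $\rho_1\le\rho_0/(10\Lambda^2)$. Let $R=4\Lambda C_1$. Fix $\delta$ as in Proposition \ref{prop:high}, with $20R\delta\le\rho_1$ and $2\delta<\varepsilon$.

\begin{lemma}\label{lem:step2}
There are $\tau_1\in(0,\delta/2)$ and $C_2>0$ with the following property. Let $R\delta/2\le\rho<\rho'\le R\delta$, and let $h$ be real and holomorphic with $M:=\|h\|_{\rho'}\le1/(4C_2)$. Let $J,J_+,J_-$ be finite unions of intervals that fill at least half of $I$, $[\tau_1,2\tau_1]$ and $[-2\tau_1,-\tau_1]$, respectively.

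Then there are finite unions $A^+$ and $A^-$ of disjoint shells, with heights in $J\cup J_+$ and in $J_-$, such that
$$
\|h-V_{A^+}+V_{A^-}\|_\rho\le M/2 .
$$
Their heights fill at most the fraction $C_2M$ of each of the three intervals.
\end{lemma}

\begin{proof}
Let $M>0$. By (b) there is a real finite sum $p=\sum c_je_j$ with $\|p-h\|_\rho\le M/10$. By (a) and the choice of $R$,
$$
|c_j|\le CMe^{-2C_1\delta\xi_j}.
$$
By Proposition \ref{prop:high} there is thus a $j_0$, independent of $h,\rho,\rho'$ and $J$, such that $\theta=\sum_{j>j_0}c_j\theta_j$ satisfies
$$
\|\theta\|_{\Sigma\times I}+\Big\|\sum_{j>j_0}c_je_j-V_J[\theta]\Big\|_{R\delta}\le\frac M{10}.
$$
In particular $0<\theta+M\le2M$ on $\Sigma\times I$. By (a) and Lemma \ref{lem:shift2}, the function
$$
q=\sum_{j\le j_0}c_je_j-MV_J[1]
$$
satisfies $\|q\|_{\rho_1}\le CM$, again with $C$ independent of $h,\rho,\rho'$ and $J$. So we can fix $\tau_1$ such that Lemma \ref{lem:low} approximates $q$ up to $M/10$. Then
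$$
\big\|h-V_J[\theta+M]-V_{J_+}[\theta_+]+V_{J_-}[\theta_-]\big\|_\rho\le3M/10 .
$$
The three densities are positive, at most $C_2M/2$ on $\Sigma$ for a suitable $C_2$, and holomorphic on $\Sigma_{20R\delta}$. By Lemma \ref{lem:shells} we can replace them by shells with a further error of at most $M/5$.
\end{proof}

We first apply Lemmas \ref{lem:low} and \ref{lem:shells} to $q=h_0$ and $J_\pm=\pm[\tau,2\tau]$, with $\tau<\tau_1/2$ small. This gives unions of shells $A_0^\pm$ such that $h_1=h_0-V_{A_0^+}+V_{A_0^-}$ satisfies $\|h_1\|_{R\delta}\le1/(4C_2)$.

Now apply Lemma \ref{lem:step2} repeatedly, along a sequence of radii that decreases strictly from $R\delta$ to $R\delta/2$. In each step we use only heights that have not been used before. This is possible because the remainders are halved in each step, so the total fraction used never exceeds $\frac14+\frac18+\dots=\frac12$.

Let $A^+$ and $A^-$ be the unions of all outer and of all inner shells. All shells are disjoint, and their distance from $\Sigma$ lies between $\tau$ and $\varepsilon$. Hence $V_{A^+}-V_{A^-}=h_0$ on $\Sigma$. The set $E=(E_0\cup A^+)\setminus A^-$ therefore satisfies
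$$
H_E=H_{E_0}-2(V_{A^+}-V_{A^-})=f\qquad\text{on }\Sigma .
$$
If $f=0$, the statement on minimality follows from Lemma \ref{lem:min} after rescaling. \qed

\end{document}
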